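\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Crt}{\mathrm{Crt}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ssc}{\sigma_{\rm sc}}
\newcommand{\Sa}{\Sigma_{\rm a}}
\newcommand{\Sq}{\Sigma_{\rm q}}
\newcommand{\cW}{\mathcal W_N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bS}{\mathbf S}

\begin{document}
\title{Quenched complexity of Gaussian random fields with isotropic increments: critical points with given indices}
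\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the critical points of each index in a typical realization of $X_N(x)+\frac\mu2\|x\|^2$, where $X_N$ is a smooth Gaussian field on $\R^N$ with isotropic increments. Throughout the glassy phase, and for every index, the count is exponentially smaller than its mean. For every structure function and all small $\mu>0$ we find its exact growth rate in probability, together with the radius and the critical value shared by almost all of these points. An example shows that the formula does not extend to the whole glassy phase in general.
\end{abstract}

\tableofcontents

\section{Introduction}

Auffinger and Zeng \cite{AZ22} determined the growth rate of the \emph{expected} number of critical points with a given index for Gaussian fields with isotropic increments. This paper asks how many such points the field actually has.

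We consider, for $\mu>0$,
\[
H_N(x)=X_N(x)+\frac\mu2\|x\|^2,\qquad x\in\R^N,
\]
where $X_N$ is a centered Gaussian field with $\E(X_N(x)-X_N(x'))^2=ND(\|x-x'\|^2/N)$ and
\[
D(r)=Ar+\int_{(0,\infty)}(1-e^{-\tau r})\,\nu(\dd\tau),\qquad A\ge0,\quad \int\frac{\tau}{1+\tau}\,\nu(\dd\tau)<\infty .
\]
The measure $\nu$ may be finite (short range correlations) or infinite (long range correlations). Negative $\mu$ is covered by passing to $-H_N$. We keep the two standing hypotheses of \cite{AZ22}.

\smallskip
\textbf{Assumption I} (Smoothness). $0<|D^{(4)}(0)|<\infty$.

\textbf{Assumption II} (Pinning). $X_N(0)=0$.
\smallskip

Let $\Crt_{N,k}(E,(R_1,R_2))$ be the number of critical points $x$ of index $k$ with $H_N(x)/N\in E$ and $R_1<\|x\|/\sqrt N<R_2$. We write $\Crt_{N,k}$ when there is no constraint on value or position, and $\Crt_N=\sum_k\Crt_{N,k}$. Put $J=\sqrt{-2D''(0)}$. For $\mu>J$ there is only one critical point with high probability \cite{Fy15,XZ22}, so we study the glassy phase $\mu<J$. The results come in two groups: first the number of critical points, then their location.

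Let $\ssc$ be the semicircle law on $[-2,2]$. For $\gamma\in[0,1]$ let $y_\gamma\in[-2,2]$ be its $\gamma$-quantile, and set
\[
t_\gamma=-\mu-Jy_\gamma,\qquad \Sa(\gamma)=\log\frac J\mu+\frac{y_\gamma^2}4-\frac12-\frac{t_\gamma^2}{2J^2}.
\]
This is the annealed complexity found in \cite[Theorems 1.1 and 1.2]{AZ22} for fixed $k$ and for $k/N\to\gamma\in(0,1)$. Our first result is that it is never the typical one.

\begin{theorem}\label{th:gap}
Assume Assumptions I and II, and let $0<\mu<J$. Then $\frac1N\log\E\Crt_{N,k}=\Sa(k/N)+o(1)$ uniformly in $0\le k\le N$, and there is $c>0$ such that
\[
\lim_{N\to\infty}\P\big(\Crt_{N,k}\le e^{-cN}\,\E\Crt_{N,k}\ \text{ for all }0\le k\le N\big)=1 .
\]
\end{theorem}

The function $s\mapsto D'(0)-D'(2s)$ is bounded and strictly concave, with slope $J^2$ at zero. So for $\mu<J$ there is a unique $s>0$ with
\[
\mu^2s=D'(0)-D'(2s),
\]
and $b:=-2D''(2s)$ lies in $(0,\mu^2)$. Define
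\begin{equation}\label{eq:Sq}
w_\gamma=\frac{\mu t_\gamma-J^2}{J^2-b},\qquad \Sq(\gamma)=\Sa(\gamma)-\frac{b\,(J^2-b)}{2\mu^2J^2}\,w_\gamma^2 .
\end{equation}
Since $\mu t_\gamma\le\mu(2J-\mu)<J^2$, we have $\Sq<\Sa$. The hypothesis of the main theorem concerns the correlation of the gradient at the scale of the confinement,
\[
\chi=\frac{D'(r_0)-A}{D'(0)-A},\qquad r_0=\frac{D'(0)-A}{\mu^2}.
\]

\begin{theorem}\label{th:main}
There is an absolute constant $\chi_0>0$ with the following property. Assume Assumptions I and II and $\chi\le\chi_0$. Then $\mu<J$, and for all integers $0\le k_N\le N$ with $k_N/N\to\gamma\in[0,1]$,
\[
\frac1N\log\Crt_{N,k_N}\longrightarrow\Sq(\gamma)>0\qquad\text{in probability}.
\]
Moreover, in probability,
\begin{equation}\label{eq:total}
\frac1N\log\Crt_N\longrightarrow\log\frac J\mu+\frac{\mu^2-J^2}{2J^2}-\frac{b\,(J^2-\mu^2)^2}{2\mu^2J^2(J^2+b)} .
\end{equation}
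\end{theorem}

\begin{remark}
For every $D$ we have $\chi\downarrow0$ as $\mu\downarrow0$, so the theorem applies on an interval $0<\mu\le\mu_0(D)$. It covers local minima, saddles of fixed index, and all diverging indices. The first two terms of \eqref{eq:total} are Fyodorov's annealed complexity \cite{Fy04}.
\end{remark}

We turn to the location of the critical points. Let
\[
\rho_\gamma^2=\frac{D'(0)+2sb\,w_\gamma}{\mu^2}+\frac{4s^2D'''(2s)\,w_\gamma^2}{\mu^2-b},\qquad
u_\gamma=\frac{\mu\rho_\gamma^2}2-\frac{D'(0)}\mu-\mu s\,w_\gamma .
\]

\begin{theorem}\label{th:loc}
In the setting of Theorem \ref{th:main}, let $E$ be an open set containing $u_\gamma$, and let $R_1<\rho_\gamma<R_2$. There is $c>0$ such that, with probability tending to one,
\[
\Crt_{N,k_N}(E,(R_1,R_2))\ge(1-e^{-cN})\,\Crt_{N,k_N}.
\]
In particular $\frac1N\log\Crt_{N,k_N}(E,(R_1,R_2))\to\Sq(\gamma)$ in probability.
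\end{theorem}

For these windows, this is the quenched counterpart of Theorems 1.3--1.5 of \cite{AZ22}. It is natural to hope that Theorem \ref{th:main} holds for all $\mu<J$. This is false, even when $\mu/J$ is arbitrarily small.

\begin{theorem}\label{th:counter}
There is an absolute constant $c>0$ such that for every large enough $J$ there is a structure function $D$, satisfying Assumption I and $-2D''(0)=J^2$, for which the following holds at $\mu=1$. Whenever $k_N/N\to\gamma\in[0,1]$, we have $\Sq(\gamma)>c$ and
\[
\lim_{N\to\infty}\P\Big(\frac1N\log\Crt_{N,k_N}\le\Sq(\gamma)-c\Big)=1 .
\]
\end{theorem}

We do not determine the quenched complexity when $\chi>\chi_0$, or in windows that miss $(u_\gamma,\rho_\gamma)$. We have not tried to optimize $\chi_0$.

Let us place these results among earlier ones. The mean number of critical points was computed in \cite{Fy04,BD07,FW07} for isotropic fields and in \cite{AZ20,AZ22} for isotropic increments. A technical assumption in the last two papers was removed in \cite{XYZ23}. Whether the mean is typical in the glassy phase is raised as a question in \cite{XZ22}. For spherical spin glasses, second moment arguments show in several regimes that the annealed complexity is the right one \cite{Su17,AG20,SZ21,BS22}, while \cite{ABA13} observed that it can fail to be so; see the survey \cite{Su26}. We know of no earlier rigorous evaluation of a positive quenched complexity of a smooth Gaussian field that differs from the annealed one.

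In physics such quantities are computed with replicas \cite{RBBC19,KK23}. The closest work is that of Lacroix-A-Chez-Toine, Le Doussal and Ros \cite{LLR26}. Under a replica symmetric ansatz, they compute the quenched complexity of equilibria of non-reciprocal random dynamical systems, in total and at a fixed fraction of unstable directions. Formula \eqref{eq:Sq} is of replica symmetric type. We have not matched it against their expressions, and we claim no priority for it as a prediction.

By Theorem \ref{th:gap}, a comparison of the first two moments cannot prove Theorem \ref{th:main}. We instead average over a small independent part of the field, which turns the count into a partition function. Integration by parts gives a closed system for the overlaps of its Gibbs measure. The system is a contraction when $\chi$ is small, as in the high temperature cavity method \cite{Ta11}. An auxiliary spherical spin excludes outliers in the Hessian, which is needed for small indices. To return to exact critical points, we reveal the remaining randomness one Taylor degree at a time and bound the quadratic variation of the logarithm of the resulting martingale. Stochastic calculus was applied to spin glass partition functions in \cite{CN95}. The point here is that components of high degree are nearly independent in different directions.

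Section \ref{se:not} sets up the notation and proves Theorem \ref{th:gap}. The partition function is studied in Section \ref{se:free}, and Theorem \ref{th:main} is proved in Section \ref{se:index}. Sections \ref{se:loc} and \ref{se:counter} prove Theorems \ref{th:loc} and \ref{th:counter}. Covariance computations are collected in the Appendix.

\section{Notation and proof of Theorem \ref{th:gap}}\label{se:not}

We drop the subscript from $H_N$ and $X_N$. We write w.h.p.\ for ``with probability tending to one'', $\varphi_\eta$ for the density of $N(0,\eta I_N)$, and $(x,x')=x\cdot x'/N$. Under Assumption I the field is a.s.\ $C^3$. We use the Kac--Rice formula, with weights and for second factorial moments, from \cite[Theorems 6.2--6.4]{AW09}.

\subsection{Normalization}

Write $X(x)=X_0(x)+\sqrt A\,G\cdot x$ with $G$ an independent standard Gaussian vector, and put $c=\sqrt A\,G/\mu$. Then $\tilde X(x)=X_0(x-c)-X_0(-c)$ has the law of $X_0$ and is independent of $G$, and
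\[
H(x-c)=\tilde X(x)+\frac\mu2\|x\|^2+X_0(-c)-\frac{A\|G\|^2}{2\mu}.
\]
So the law of $(\Crt_{N,k})_k$ does not depend on $A$. The translation lowers $H/N$ by $A/(2\mu)+o(1)$. By Markov's inequality given $\tilde X$, it raises $\|x\|^2/N$ by $A/\mu^2$, up to any fixed error, for all but an exponentially small fraction of the critical points of a given index in a ball of radius $O(\sqrt N)$. This agrees with the dependence of $u_\gamma$ and $\rho_\gamma$ on $A$, so we may take $A=0$. Rescaling $x$ and $H$, we assume in Sections \ref{se:not}--\ref{se:loc} and in the Appendix that
\[
A=0,\qquad\mu=1,\qquad D'(0)=1 .
\]
Set $f=D'$, $j=-2D''$ and $\kappa=4D'''$. Then $f(r)=\int e^{-\tau r}\pi(\dd\tau)$ for the probability measure $\pi=\tau\nu$, and $\chi=f(1)$. Jensen's inequality gives
\begin{equation}\label{eq:chi}
J^2\ge2\log(1/\chi),\qquad f(r)\le\chi^r\quad(0\le r\le1).
\end{equation}

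By Lemma \ref{le:cov} there is a stationary field $T$, jointly Gaussian with $X$, such that
\begin{equation}\label{eq:hess}
\nabla^2H(x)=J\big(W(x)-yI\big),\qquad y=-\frac{1+T(x)/N}J .
\end{equation}
For each $x$, the variables $\nabla X(x)\sim N(0,I)$, $T(x)\sim N(0,NJ^2)$ and $W(x)$ are independent, and $W(x)$ is a GOE matrix with $\E W_{il}^2=(1+\delta_{il})/N$. Below, $y$ and $T$ are always related as in \eqref{eq:hess}, so that $y=y_\gamma$ means $T/N=t_\gamma$.

Let $\Psi(y)=\int\log|y-u|\,\ssc(\dd u)$. This even $C^1$ function equals $y^2/4-1/2$ on $[-2,2]$. It is concave on $[2,\infty)$, and $0<\Psi'<1$ on $(2,\infty)$. For $b\in[0,1]$ and $J>1$ put
\[
\Lambda_b(g)=\frac{J^2g^2}2-\frac{b(1-g)^2}2,\qquad g_b(\gamma)=\frac{t_\gamma-b}{J^2-b}.
\]
Then $\Lambda_b'(g_b)=t_\gamma$, $Jg_b(0)>1$ and $Jg_b(1)<-1$. Define
\begin{align}
\Sigma(\gamma,b)&=\log J+\Psi(y_\gamma)-g_bt_\gamma+\Lambda_b(g_b)\notag\\
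&=\log J+\Psi(y_\gamma)-\frac b2-\frac{(t_\gamma-b)^2}{2(J^2-b)}=\Sa(\gamma)-\frac{b(J^2-t_\gamma)^2}{2J^2(J^2-b)}.\label{eq:Sigma}
\end{align}
This decreases in $b$, and $\Sq(\gamma)=\Sigma(\gamma,j(2s))$. For $J$ larger than an absolute constant,
\begin{equation}\label{eq:largeJ}
|g_b(\gamma)|<3/J,\qquad\Sigma(\gamma,b)\ge\log J-4 .
\end{equation}

\subsection{Random matrix estimates}

For a symmetric matrix $W$ with eigenvalues $\lambda_1\le\dots\le\lambda_N$, let
\[
\Delta_k(W,y)=|\det(W-y)|\,\one\{\lambda_k<y<\lambda_{k+1}\},\qquad\lambda_0=-\infty,\quad\lambda_{N+1}=\infty .
\]
Let $\cW$ be the set of $W$ whose empirical spectral measure is within $N^{-1/4}$ of $\ssc$ in the Wasserstein-1 distance. By \cite[Theorem 5]{MMS14}, for a GOE matrix this distance exceeds $a$ with probability at most $e^{-cN^2a^2}$ once $a\ge C\sqrt{\log N/N}$. So $\P(W\notin\cW)\le e^{-cN^{3/2}}$, and the same holds after adding a fixed rank one matrix of bounded norm. By Cauchy--Schwarz, the event $W\notin\cW$ contributes at most $e^{-cN^{3/2}}$ to each Kac--Rice expectation below. We call such terms negligible.

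We say that $W$ is \emph{separated} if all its eigenvalue gaps are at least $N^{-4}$.

\begin{lemma}\label{le:det}
\emph{(a)} Fix $b\in[0,1]$. Uniformly in $k$, $W\in\cW$ and $T\in\R$, with $\gamma=k/N$,
\[
\Delta_k(W,y)\le\exp N\big[\Psi(y_\gamma)+g_b(\gamma)(T/N-t_\gamma)+o(1)\big].
\]
\emph{(b)} Let $k_N/N\to\gamma$ and $\delta>0$. For large $N$, every separated $W\in\cW$ with $\|W\|\le2+\delta$ satisfies
\[
\int_{|y-y_\gamma|\le3\delta}\Delta_{k_N}(W,y)\,\dd y\ge\exp N[\Psi(y_\gamma)-4\delta].
\]
\emph{(c)} If $W''$ is GOE and $\eta>0$ is fixed, then $M+\sqrt\eta\,W''$ is separated w.h.p., uniformly over symmetric matrices $M$.
\end{lemma}

\begin{proof}
For $W\in\cW$, uniformly in $y$,
\begin{equation}\label{eq:logdet}
\sum_i\log\big(|\lambda_i-y|\vee N^{-1/8}\big)=N[\Psi(y)+o(1)],\qquad\#\{i:|\lambda_i-y|\le N^{-1/8}\}=O(N^{7/8}),
\end{equation}
as one sees with $N^{1/8}$-Lipschitz test functions.

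(a) By \eqref{eq:logdet}, $\Delta_k\le e^{N[\Psi(y)+o(1)]}$. Passing to a subsequence, assume that $k/N\to\gamma$. If $\Delta_k\ne0$, then $\ssc((-\infty,y])=\gamma+o(1)$. For $0<\gamma<1$ this gives $y=y_\gamma+o(1)$, and the claim follows. For $\gamma=0$ it gives $y\le-2+o(1)$. Since $\Psi$ is 1-Lipschitz and $Jg_b>1$, the function $\Psi(y)+Jg_by$ is increasing, and the claim follows again. The case $\gamma=1$ is the same, with $Jg_b<-1$.

(b) The interval $(\lambda_k,\lambda_{k+1})$ contains a subinterval of length $N^{-4}/3$, inside $[y_\gamma-3\delta,y_\gamma+3\delta]$, whose distance to the spectrum is at least $N^{-4}/3$. On it, \eqref{eq:logdet} gives $\log\Delta_k\ge N[\Psi(y)-o(1)]$.

(c) Consider the map that adds $iN^{-4}$ to the $i$th eigenvalue and keeps the eigenvectors. On matrices with simple spectrum it is injective, and its values are separated. Its Jacobian is a ratio of Vandermonde determinants and is at least one. It moves a matrix by at most $N^{-5/2}$ in Hilbert--Schmidt norm. On the event $\|W''\|_{\rm HS}\le2\sqrt N$, which holds w.h.p., it therefore changes the density of $M+\sqrt\eta\,W''$ by a factor $1+O(1/N)$. So the image of this event has probability $1-o(1)$.
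\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gap}]
The Kac--Rice formula gives $\E\Crt_{N,k}=J^N\E\Delta_k(W,y)$, because $\int\varphi_1=1$. Lemma \ref{le:det}(a) with $b=0$ bounds this from above. Parts (b) and (c), with $\|W\|\to2$ and the Gaussian density of $y$, bound it from below along any sequence with $k/N$ convergent. This proves the first assertion.

Now tilt the law of the field by $e^{hT(0)}$ with $0<h<1$, and write $r=\|x\|^2/N$. By Lemma \ref{le:cov}, the tilt shifts $\nabla X(x)$ by $hj(r)x$, shifts $T(x)$ by $Nhj(r)$, and shifts $W(x)$ by a rank one matrix of norm $hr\kappa(r)/J\le C$. Note that $g_0(\gamma)\le\bar g:=(2J-1)/J^2<1$. The Kac--Rice formula and Lemma \ref{le:det}(a) give, up to a negligible term and uniformly in $k$,
\[
\E\big[\Crt_{N,k}\,e^{hT(0)}\big]\le e^{N[\Sa(k/N)+J^2h^2/2+o(1)]}\int e^{Nh\bar gj(r)}\varphi_1\big((1+hj(r))x\big)\,\dd x .
\]
In polar coordinates the integral is $e^{N[\Theta(h)+o(1)]}$, where
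\[
\Theta(h)=\sup_{r>0}\Big\{\tfrac12\big[1+\log r-r(1+hj(r))^2\big]+h\bar gj(r)\Big\}.
\]
At $h=0$ the supremum is zero and is attained only at $r=1$. Hence $\Theta'(0+)=j(1)(\bar g-1)<0$, and we can fix $h$ with $3c:=-\Theta(h)-J^2h^2/2>0$. By Markov's inequality,
\[
\P\big(\Crt_{N,k}>e^{-cN}\E\Crt_{N,k},\ T(0)\ge-N^{2/3}\big)\le e^{-2cN+o(N)} .
\]
Sum over $k$ and use $T(0)\sim N(0,NJ^2)$.
\end{proof}

\section{Free energy of a regularized count}\label{se:free}

In Sections \ref{se:free}--\ref{se:loc} we assume $\chi\le\chi_0$, and decrease the absolute constant $\chi_0$ finitely many times. By \eqref{eq:chi}, $J$ is then as large as we wish.

Let $\theta\in[0,1)$, $\eta=1-\theta$, $|g|\le3/J$ and $|\beta|\le1$. Let $\dd v$ be the uniform probability measure on the sphere $\|v\|^2=N$, and put
\[
U(x,v)=gT(x)+\beta\,v\cdot W(x)v,\qquad\Var\,U=N(J^2g^2+2\beta^2)\le11N .
\]
Define
\begin{equation}\label{eq:Z}
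Z=Z(\theta,g,\beta)=\iint\varphi_\eta\big(x+\sqrt\theta\,\nabla X(x)\big)\exp\Big(\sqrt\theta\,U(x,v)-\frac\theta2\Var\,U\Big)\,\dd x\,\dd v .
\end{equation}
The expectation of the integrand is $\varphi_1(x)$, so $\E Z=1$. Let $s_\theta$ be the positive solution of $s=1-\theta f(2s)$. It is unique by concavity, lies in $[\frac12,1]$, and is continuous in $\theta\in[0,1]$. Put $b_\theta=\theta j(2s_\theta)$. Then $b_\theta\le\frac14$ for small $\chi_0$, and $b_1=b$.

\begin{proposition}\label{pr:free}
For $\theta,g,\beta$ as above, $\frac1N\log Z\to-\frac12b_\theta(1-g)^2$ in $L^2$.
\end{proposition}

Let $\langle\cdot\rangle$ denote the average over independent replicas $(x_a,v_a)$ drawn from the normalized integrand of \eqref{eq:Z}. Set
\begin{equation}\label{eq:p}
p_a=-\eta^{-1}\big(x_a+\sqrt\theta\,\nabla X(x_a)\big),\qquad\xi_a=(x_a,p_a,v_a),\qquad r_{ac}=\|x_a-x_c\|^2/N .
\end{equation}
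For deterministic $\xi=(x,p,v)$ let $\cU(\xi)=p\cdot\nabla X(x)+U(x,v)$. The covariance of $\cU$ is $NK(\xi_1,\xi_2)$, with $K$ given in Lemma \ref{le:cov}. The role of $\cU$ is that the first variation of the logarithm of the integrand with respect to the field is $\sqrt\theta\,\delta\cU(\xi)$, with $p$ held fixed.

\subsection{A priori estimates}

\begin{lemma}\label{le:apriori}
\emph{(a)} Let $O=\|x\|^2+\|p\|^2+N\|\nabla^2X(x)\|$. Locally uniformly in $\theta\in[0,1)$, we have $\E\langle O^m\rangle=O(N^m)$ for every $m$, and $\Var\log Z=O(N)$. Also
\begin{equation}\label{eq:deriv}
\partial_\theta\,\frac1N\E\log Z=-\frac12\E\langle K(\xi_1,\xi_2)\rangle .
\end{equation}
\emph{(b)} There are absolute constants $L\ge2$ and $\ell\in(0,1)$ as follows. Along any subsequence on which $\E\log Z\ge-N$, the $\E\langle\cdot\rangle$-probability of
\[
1/L<(x_1,x_1)<L,\qquad r_{12}>\ell,\qquad O\le C_{\theta,D}N
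\]
tends to one.
\end{lemma}

\begin{proof}
(a) Jensen's inequality with respect to $\varphi_1(x)\,\dd x\,\dd v$ shows that the negative part of $\log Z$ is $O(N)$ in every $L^m$. For small $c=c(\theta,D)$, a Gaussian computation gives $\E[Z\langle e^{cO}\rangle]\le e^{CN}$. Hence $\log\langle e^{cO}\rangle$ is $O(N)$ in every $L^m$, and the moment bounds follow. The Gaussian Poincar\'e inequality gives $\Var\log Z\le N\E\langle K(\xi_1,\xi_2)\rangle=O(N)$.

Replace $\sqrt\theta(X,T)$ by a Brownian motion at time $\theta$. Since $\nabla X(x)$ and $U(x,v)$ are independent, the integrand of \eqref{eq:Z} becomes a martingale in $\theta$. It\^o's formula for $\log Z$ then gives \eqref{eq:deriv}.

(b) By (a), $Z\ge e^{-2N}$ w.h.p. Under $\E[Z\langle\cdot\rangle]$ the vector $x_1$ is standard Gaussian. Choose $L$ so that it violates the first condition with probability at most $e^{-3N}$. The third condition follows in the same way from $\E[Z\langle e^{cO}\rangle]\le e^{CN}$.

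For two replicas, the exponential weights contribute a factor $e^{\theta\Cov(U_1,U_2)}\le e^{11N}$ and shift the mean of the gradients. We bound the Gaussian density of the gradients by its maximum. If $f(\ell)\le\frac12$, Lemma \ref{le:two} gives for large $N$
\[
\E\big[Z^2\langle\one\{(x_1,x_1)<L,\ r_{12}\le\ell\}\rangle\big]\le C_\theta\,e^{11N}(eL)^{N/2}(6\ell)^{N/2}.
\]
Choose $\ell$ so that this is at most $e^{-5N}$, and then $\chi_0$ so that $f(\ell)\le\frac12$.
\end{proof}

\subsection{Equations for the overlaps}

Let $\bS$ be the array of all products $(\omega,\omega')$ with $\omega,\omega'\in\{x_a,p_a,v_a:a\le3\}$, under the convention that
\begin{equation}\label{eq:conv}
(p_a,p_a)\quad\text{stands for}\quad\|p_a\|^2/N-1/\eta .
\end{equation}
For $\bullet\in\{x,p,v\}$, let $\partial^\bullet_\omega K$ be the derivative of $K$ in direction $\omega$ with respect to the $\bullet$-component of its first argument. Put
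\[
\cD^\bullet_\omega=\partial^\bullet_\omega K(\xi_1,\xi_2)-2\,\partial^\bullet_\omega K(\xi_1,\xi_3),
\]
regarded as a function of $\bS$ using \eqref{eq:conv}.

In the setting of Lemma \ref{le:apriori}(b), pass to a further subsequence on which $\bS$ converges in law. The limit is bounded and exchangeable, with $(x_a,x_a)\le L$ and $r_{ac}\ge\ell$ for $a\ne c$. Let $\E_2$ be conditional expectation given the overlaps of replicas 1 and 2.

\begin{lemma}\label{le:SD}
The limit satisfies, almost surely,
\begin{align}
(x_1+p_1,\omega)+\one\{\omega=p_1\}&=-\theta\,\E_2\cD^p_\omega,&&\omega\in\{x_1,x_2,v_1,v_2,p_1,p_2\},\label{eq:P}\\
(p_1,\omega)+\one\{\omega=x_1\}&=-\theta\,\E_2\cD^x_\omega,&&\omega\in\{x_1,x_2\},\label{eq:X}\\
(v_1,\omega)&=\theta\,\E_2\cD^v_{\omega^\perp},&&\omega\in\{x_1,x_2,v_2\},\label{eq:V}
\end{align}
where $\omega^\perp=\omega-(v_1,\omega)v_1$.
\end{lemma}

\begin{proof}
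Let $F$ be a smooth compactly supported function of the overlaps of replicas 1 and 2. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\frac{\sqrt\theta}N\E\langle F\,\partial^\bullet_\omega\cU(\xi_1)\rangle=\theta\,\E\big\langle F\,[\partial^\bullet_\omega K(\xi_1,\xi_1)+\cD^\bullet_\omega]\big\rangle+\mathrm{(I)}+\mathrm{(II)},
\end{equation}
for the moment without \eqref{eq:conv}. The extra terms arise because $p_1,p_2$ depend on the field.

Term (I) comes from differentiating $F$. The functional $\partial^\bullet_\omega\cU$ has variance $O(N)$, so the corresponding variation of $p_c$ has norm $O(\sqrt N)$ and changes each overlap by $O(1)$. Thus $\mathrm{(I)}=O(1/N)$. These bounds, and uniform integrability in the limit, follow from Lemma \ref{le:apriori}(a) and the Cauchy--Schwarz inequality for covariances.

Term (II) comes from differentiating the coefficients of $\partial^\bullet_\omega\cU(\xi_1)$. For $\bullet=v$ they do not involve $p$. For $\bullet=x$ they involve $p_1$, but $\nabla^2X(x_1)$ and $\nabla X(x_1)$ are uncorrelated. So (II) vanishes unless $\bullet=p$ and $\omega=p_c$, in which case
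\[
\mathrm{(II)}=-\frac\theta{\eta N}\E\big\langle F\operatorname{tr}\Cov(\nabla X(x_1),\nabla X(x_c))\big\rangle=-\frac\theta\eta\E\langle Ff(r_{1c})\rangle+O(1/N).
\]

To get \eqref{eq:P}, use \eqref{eq:p} in the form $(x_1,\omega)+\eta(p_1,\omega)+\sqrt\theta\,\partial^p_\omega\cU(\xi_1)/N=0$. We have $\partial^p_\omega K(\xi_1,\xi_1)=(p_1,\omega)$ and $\eta+\theta=1$. For $\omega=p_1$, term (II) is $-\theta/\eta=1-1/\eta$, which produces \eqref{eq:conv} and the indicator. For $\omega=p_2$, it combines with the term $f(r_{12})(p_2,p_2)$ of $\cD^p_\omega$ to produce \eqref{eq:conv}.

To get \eqref{eq:X}, integrate by parts in $x_1$ against the vector field $F\omega$. The divergence of $\omega$ is $N\one\{\omega=x_1\}$, and the logarithmic derivative of the weight is $p_1\cdot\omega+\sqrt\theta\,\partial^x_\omega\cU(\xi_1)$. The derivative of $F$ is $O(1)$. Divide by $N$ and use \eqref{eq:ibp}, noting that $\partial^x_\omega K(\xi_1,\xi_1)=0$ by stationarity.

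To get \eqref{eq:V}, integrate by parts on the sphere against $F\omega^\perp$. The divergence of $\omega^\perp$ is $-(N-1)(v_1,\omega)$, and $\partial^v_{\omega^\perp}K(\xi_1,\xi_1)=0$.
\end{proof}

In the next lemma $w=g-1$, $s=s_\theta$, and $f,j,\kappa$ are evaluated at $2s$. Put
\begin{equation}\label{eq:RS}
P=\frac{\theta\kappa w^2}{1-\theta j},\qquad R=-sP-\theta jw,\qquad q+s=1+2\theta jws+s^2P .
\end{equation}

\begin{lemma}\label{le:contr}
The limit $\bS$ equals the deterministic array $\bS^*$ given by
\[
(x_a,x_c)=q+s\delta_{ac},\quad(p_a,x_c)=R-\delta_{ac},\quad(p_a,p_c)=P,\quad(v_a,v_c)=\delta_{ac},\quad(v_a,x_c)=(v_a,p_c)=0 .
\]
\end{lemma}

\begin{proof}
We first check that $\bS^*$ solves the system. Each monomial of $K^v$ in \eqref{eq:Kv} has at least two factors that vanish at $\bS^*$, so $K^v$ does not contribute. The equations with $\omega=v_c$ and equation \eqref{eq:V} read $0=0$. With $\bar x=x_1+x_2-2x_3$ and $\bar p=p_1+p_2-2p_3$, differentiation of \eqref{eq:K} gives
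\[
\cD^p_\omega=f\,(\omega,\bar p-p_1)-jw\,(\omega,\bar x),\qquad\cD^x_\omega=(jP+\kappa w^2)(\omega,\bar x)-jw\,(\omega,\bar p).
\]
We have $(x_c,\bar x)=s$, $(x_c,\bar p)=(p_c,\bar x)=-1$ and $(p_c,\bar p)=0$ for $c=1,2$. Since $1-\theta f=s$, the remaining equations become
\[
q+sR=\theta f+\theta jws,\qquad R+sP+\theta jw=0,\qquad R+\theta(jP+\kappa w^2)s+\theta jw=0 .
\]
These follow from \eqref{eq:RS}.

For uniqueness, let
\[
\eps=\max_{0\le i\le5}\,\sup_{r\ge\ell}|f^{(i)}(r)|\le Cf(\ell/2)\le C\chi_0^{\ell/2}.
\]
In this proof $C$ is absolute. Each $\cD^\bullet_\omega$ is a polynomial in the overlaps. Every coefficient is a bounded multiple of some $f^{(i)}(r_{1c})$ with $i\le4$ and $c\in\{2,3\}$.

Let $m_1$ and $m_2$ be the essential suprema of the absolute values of the overlaps containing one and two $p$'s. They are finite. Overlaps containing no $p$ are bounded by $L$. The kernel $K$ is affine in $p_1$ and in $p_2$. So \eqref{eq:P}, first with $\omega\in\{x_c,v_c\}$ and then with $\omega=p_c$, gives
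\[
m_1\le L+C\eps(1+m_1),\qquad m_2\le1+m_1+C\eps(1+m_1^2+m_2).
\]
For small $\eps$, both $\bS$ and $\bS^*$ therefore lie in the convex set where all entries are at most $C$ in absolute value and $r_{ac}\ge\ell$ for $a\ne c$. On this set each $\cD^\bullet_\omega$ is $C\eps$-Lipschitz.

Let $d$ be the largest $L^\infty$ norm of an entry of $\bS-\bS^*$, and subtract the two systems. By exchangeability, \eqref{eq:X} bounds the $(p,x)$ entries by $C\eps d$, and \eqref{eq:V} does the same for the $(v,x)$ and $(v,v)$ entries. Then \eqref{eq:P} bounds the $(x,x)$, $(p,v)$ and $(p,p)$ entries. So $d\le C\eps d$, and $d=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:free}]
Fix $\theta_0<1$. By Lemma \ref{le:apriori}(a), the functions $\theta\mapsto\frac1N\E\log Z$ are uniformly Lipschitz on $[0,\theta_0]$, and they vanish at zero. Let $\psi$ be a subsequential uniform limit. At every $\theta$ with $\psi(\theta)>-1$, Lemma \ref{le:contr} gives $\E\langle K(\xi_1,\xi_2)\rangle\to fP+jw^2$ along this subsequence. Differentiating the equation for $s_\theta$ gives $s_\theta'=-f/(1-\theta j)$, so
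\[
w^2\,\frac{\dd b_\theta}{\dd\theta}=w^2\Big(j+\frac{\theta\kappa f}{1-\theta j}\Big)=jw^2+fP .
\]
By \eqref{eq:deriv} and dominated convergence, $\psi(\theta)=-b_\theta w^2/2$ up to the first time $\psi$ reaches $-1$. As $b_\theta w^2/2\le\frac12$, it never does. The variance bound completes the proof.
\end{proof}

\section{Critical points with a given index}\label{se:index}

Write $X=\sqrt\theta X'+\sqrt\eta X''$ with independent copies $X',X''$. Given $(X',T')$, define a measure $\fm$ on triples $(x,W,T)$ as follows. The point $x$ has intensity $\varphi_\eta(x+\sqrt\theta\nabla X'(x))\,\dd x$, and
\[
W=\sqrt\theta\,W'(x)+\sqrt\eta\,W'',\qquad T=\sqrt\theta\,T'(x)+\sqrt\eta\,T'',
\]
where $W''$ is GOE and $T''\sim N(0,NJ^2)$ are independent. Under $\E\fm$, the three variables are independent with laws $N(0,I)$, GOE and $N(0,NJ^2)$. The Kac--Rice formula for $X''$ reads
\begin{equation}\label{eq:KR}
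\E[\Crt_{N,k}\mid X']=J^N\int\Delta_k(W,y)\,\dd\fm .
\end{equation}
Let $S_\beta(W)=\int e^{\beta v\cdot Wv}\,\dd v$. Integrating out $W''$ and $T''$, we get from Proposition \ref{pr:free} that, in probability,
\begin{equation}\label{eq:mgf}
\frac1N\log\int e^{gT}S_\beta(W)\,\dd\fm=\frac{J^2g^2}2+\beta^2+\frac1N\log Z(\theta,g,\beta)\longrightarrow\Lambda_{b_\theta}(g)+\beta^2 .
\end{equation}

\subsection{Upper bound}

\begin{proposition}\label{pr:ub}
For every $\delta>0$, w.h.p.\ $\Crt_{N,k}\le e^{N[\Sq(k/N)+\delta]}$ for all $k$.
\end{proposition}

\begin{proof}
By convexity in $g$, the convergence \eqref{eq:mgf} with $\beta=0$ is locally uniform on $|g|<3/J$. Insert Lemma \ref{le:det}(a) with $b=b_\theta$ into \eqref{eq:KR}. We find that w.h.p.
\[
\E[\Crt_{N,k}\mid X']\le e^{N[\Sigma(k/N,b_\theta)+\delta/3]}\qquad\text{for all }k .
\]
Take $\theta$ close to one and apply Markov's inequality given $X'$.
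\end{proof}

\subsection{Lower bound for the conditional mean}

Let $k_N/N\to\gamma$ and $B=\{x:1/L<(x,x)<L\}$. For $Q\subset B$, let $\Crt^\flat(Q)$ be the number of critical points in $Q$ of index $k_N$ with $\|\nabla^2H\|<5J$.

\begin{proposition}\label{pr:cond}
For all $\theta<1$ and $\delta>0$, w.h.p.\ $\E[\Crt^\flat(B)\mid X']\ge e^{N[\Sigma(\gamma,b_\theta)-\delta]}$.
\end{proposition}

\begin{proof}
Let $g=g_{b_\theta}(\gamma)$, and let $\fm_g$ be the probability measure proportional to $e^{gT}\fm$. Fix $\delta'\in(0,\frac18)$. We claim that the $\fm_g$-mass of each of the following events tends to one in probability.
\begin{enumerate}
\item[(i)] $|y-y_\gamma|\le\delta'$. This follows from \eqref{eq:mgf} near $g$ and Chernoff's bound, since $\Lambda_{b_\theta}'(g)=t_\gamma$.
\item[(ii)] $x\in B$, $W\in\cW$ and $\|W\|\le L'$, for a large absolute constant $L'$. The complement has probability at most $3e^{-3N}$ under $\E\fm$, where $(x,W)$ is independent of $T$. Also $Z(\theta,g,0)\ge e^{-N}$ w.h.p.
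\item[(iii)] $W$ is separated. Given $x$, the matrix $W''$ is still GOE under $\fm_g$, so Lemma \ref{le:det}(c) applies.
\item[(iv)] $\|W\|\le2+\delta'$.
\end{enumerate}
For (iv) we use the following case of \cite[Theorem 6]{GM05}. If the spectral measure of $W$ tends to $\ssc$, its smallest eigenvalue converges, and its largest eigenvalue tends to $a\ge2$, then
\[
\frac1N\log S_{1/2}(W)\to\frac12\big(a-1-\Psi(a)\big).
\]
This limit is $\frac14$ at $a=2$ and is strictly increasing in $a$. By compactness and symmetry, there is $c>0$ such that $S_{1/2}+S_{-1/2}\ge e^{N(1/4+c)}$ whenever $N$ is large, (ii) holds and (iv) fails. On the other hand, \eqref{eq:mgf} gives $\int S_{\pm1/2}\,\dd\fm_g=e^{N(1/4+o(1))}$ in probability. Markov's inequality proves (iv).

Under $\fm_g$ and given $x$, the variable $y$ is independent of $W$ and Gaussian with variance $\eta/N$. By (i), its conditional mean is within $\delta'$ of $y_\gamma$ for a set of $x$ of mass tending to one. For such $x$, its density on $|y-y_\gamma|\le3\delta'$ is at least $e^{-8N\delta'^2/\eta}$. On this interval $e^{-gT}\ge e^{-N(gt_\gamma+9\delta')}$, and (iv) gives $J\|W-y\|<5J$. Now use \eqref{eq:KR} for $\Crt^\flat$, together with Lemma \ref{le:det}(b). W.h.p.,
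\[
\E[\Crt^\flat(B)\mid X']\ge\frac{J^N}2\exp N\Big[\Psi(y_\gamma)-gt_\gamma-13\delta'-\frac{8\delta'^2}\eta\Big]\int e^{gT}\,\dd\fm .
\]
Apply \eqref{eq:mgf} and take $\delta'$ small.
\end{proof}

\subsection{From the conditional mean to the count}

Fix $\tau_0>0$ with $\nu([\tau_0,\infty))>0$. Up to an additive constant, which plays no role here, $X$ is the sum of a stationary field $X^\circ$ with covariance $\frac N2\int_{\tau\ge\tau_0}e^{-\tau\|x-x'\|^2/N}\nu(\dd\tau)$ and an independent field. Expanding $e^{2\tau x\cdot x'/N}$ gives $X^\circ=\sum_{n\ge0}X^{(n)}$ with independent terms. Here $X^{(n)}(x)$ is an isonormal process on
\[
\mathcal H_n=L^2\big([\tau_0,\infty),\nu;\mathrm{Sym}^n\R^N\big)
\]
evaluated at
\[
e_n(x)(\tau)=\sqrt{\frac N{2\,n!}}\;e^{-\tau\|x\|^2/N}\Big(\frac{2\tau}N\Big)^{n/2}x^{\otimes n}.
\]
For a field $Y$, let $\Gamma[Y]$ be the covariance of the jet $(\nabla Y(x),\nabla^2Y(x))$, and put $\Gamma_{>n}=\sum_{m>n}\Gamma[X^{(m)}]$. Let $\mathcal V_n(x)\subset\mathcal H_n$ be the span of the first and second derivatives of $e_n$ at $x$.

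\begin{lemma}\label{le:fock}
\emph{(a)} For $x\in B$ and all $n$,
\[
\Gamma[X^{(n)}]\le C_D(n+1)^3\,\Gamma_{>n},\qquad\Gamma[X]\le e^{C_D(n+1)^2}\,\Gamma_{>n}.
\]
\emph{(b)} For $\ell_1\in(0,1)$ there are $C$ and $\vartheta<1$ as follows. If $\cos^2\angle(x,x')\le1-\ell_1$, $h\in\mathcal V_n(x)$ and $h'\in\mathcal V_n(x')$, then $|h\cdot h'|\le C\vartheta^n\|h\|\|h'\|$.
\end{lemma}

\begin{proof}
(a) For $h\in\mathcal H_n$ write $\hat h(z)=h\cdot e_n(z)$, and let $l(z)=x\cdot z/\|x\|^2$. The function $l\hat h$ corresponds to the element
\[
\tau\mapsto\Big(\frac{(n+1)N}{2\tau}\Big)^{1/2}\frac{\mathrm{Sym}(h(\tau)\otimes x)}{\|x\|^2}
\]
of $\mathcal H_{n+1}$, whose norm is at most $\sqrt{(n+1)L/(2\tau_0)}\,\|h\|$. Since $1-l$ vanishes at $x$, the function
\[
\big(1-(1-l)^3\big)\hat h=(3l-3l^2+l^3)\,\hat h
\]
has the same jet at $x$ as $\hat h$. It corresponds to an element of $\mathcal H_{n+1}\oplus\mathcal H_{n+2}\oplus\mathcal H_{n+3}$ of norm at most $C_D(n+1)^{3/2}\|h\|$. The jets of the unit ball form the covariance ellipsoid, so this proves the first inequality.

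It follows that $\Gamma_{>n-1}\le C_D(n+1)^3\Gamma_{>n}$, which we iterate. Finally $\Gamma[X]\le C_D\Gamma[X^\circ]$. Indeed, for both fields the gradient and Hessian are independent, and their covariances are positive multiples of the same two matrices.

(b) Let $\Pi_x$ be the projection on $\R x$, and let $\Pi_x^a=\Pi_x+a(I-\Pi_x)$ for $a\in(0,1)$. Elements of $\mathcal V_n(x)$ have at most two tensor factors orthogonal to $x$. Hence $h=(\Pi_x^a)^{\otimes n}\tilde h$ with $\|\tilde h\|\le a^{-2}\|h\|$, and similarly for $h'$. Thus
\[
|h\cdot h'|\le a^{-4}\|\Pi_x^a\Pi_{x'}^a\|^n\|h\|\|h'\|,\qquad\|\Pi_x^a\Pi_{x'}^a\|\le\sqrt{1-\ell_1}+3a .
\]
Take $a$ small.
\end{proof}

Partition $\R^N$ into cubes of side $\sqrt{\ell_1}$, and call their nonempty intersections with $B$ \emph{cells}. Two cells are \emph{neighbors} if they contain points with $\cos^2\angle(x,x')>1-\ell_1$. Let $d_N$ be the largest number of neighbors of a cell.

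\begin{lemma}\label{le:cells}
One can choose an absolute constant $\ell_1$ so that, for $\chi_0$ small and $N$ large,
\[
d_N\sum_{\text{cells }Q}\E\,\Crt^\flat(Q)^2\le J^{2N}e^{-13N}.
\]
\end{lemma}

\begin{proof}
Here $C$ is absolute and does not depend on $\ell_1$. Comparing volumes, there are at most $(C/\sqrt{\ell_1})^N$ cells. The cubes of the neighbors of a cell lie in a cylinder of radius $C\sqrt{\ell_1N}$ and length $C\sqrt N$, so $d_N\le C^N$.

Given $\ell_1$, take $\chi_0$ so small that $f(\ell_1)\le\frac12$ and $J\sqrt{\ell_1}\ge1$. The Kac--Rice formula gives $\E\Crt^\flat(Q)\le(CJ\sqrt{\ell_1})^N$. For the second factorial moment, let $z=x'-x$ and
\[
\zeta=\nabla^2H(x)z-\nabla H(x')+\nabla H(x).
\]
This is a centered Gaussian vector with $\E\|\zeta\|^2\le C_D\|z\|^4$. If $x$ and $x'$ are critical and $\|\nabla^2H(x)\|<5J$, then $|\det\nabla^2H(x)|\le(5J)^{N-1}\|\zeta\|/\|z\|$.

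If $G$ is a standard Gaussian vector, jointly Gaussian with $\zeta$, then
\[
\E\big[\|\zeta\|\,\big|\,G=a\big]e^{-\|a\|^2/2}\le(\E\|\zeta\|^2)^{1/2}(1+\|a\|)e^{-\|a\|^2/2}\le2(\E\|\zeta\|^2)^{1/2}.
\]
Apply this to the standardized pair of gradients and use Lemma \ref{le:two} with $\theta=1$. The two-point Kac--Rice intensity in a cell is at most
\[
C_D(5J)^{2N}(2\pi)^{-N}\|z\|\Big(\frac{\|z\|^2}{2\ell_1N}\Big)^{-N/2}.
\]
Integrating with \eqref{eq:int} gives $\E\Crt^\flat(Q)^2\le(CJ^2\ell_1)^N$. The quantity in the lemma is thus at most $(CJ^2\sqrt{\ell_1})^N$. Take $\ell_1$ small.
\end{proof}

\begin{proposition}\label{pr:lb}
For every $\delta\in(0,\frac1{10})$, w.h.p.\ $\Crt^\flat(B)\ge e^{N[\Sq(\gamma)-5\delta]}$.
\end{proposition}

\begin{proof}
1. \emph{The martingale.} We shall choose $n_0$ large and then $\theta$ close to one. Put $X_{\rm low}=X-\sum_{n>n_0}X^{(n)}$, and decompose $X'$ and $X''$ in the same way. Then
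\[
X=\sqrt\theta\,X'_{\rm low}+\sum_{n\ge n_0}Y_n,\qquad Y_{n_0}=\sqrt\eta\,X''_{\rm low},\qquad Y_n=X^{(n)}\quad(n>n_0),
\]
with independent terms. Start from $\mathcal F_{n_0}=\sigma(X'_{\rm low})$. During the time interval $[n,n+1]$, reveal $Y_n$ as the endpoint of a Brownian motion. Let
\[
M_u^Q=\E[\Crt^\flat(Q)\mid\mathcal F_u],\qquad M_u=\sum_QM_u^Q .
\]
Then $M_u\to\Crt^\flat(B)$ a.s.\ as $u\to\infty$.

The variable $M_{n_0}$ is the conditional expectation of $\E[\Crt^\flat(B)\mid X']$ given $X'_{\rm low}$. By Markov's inequality, Proposition \ref{pr:cond} and \eqref{eq:largeJ}, w.h.p.
\begin{equation}\label{eq:start}
M_{n_0}\ge e^{N[\Sigma(\gamma,b_\theta)-2\delta]}\ge e^{N[\Sq(\gamma)-3\delta]}\ge J^Ne^{-5N},
\end{equation}
provided $\theta$ is close to one.

2. \emph{A gradient bound.} Let $u\in[n,n+1]$. The Kac--Rice formula gives $M_u^Q=\int_Q\varrho_u(x)\,\dd x$, where $\varrho_u(x)=\varrho(\zeta_u(x),\Gamma_u(x))$. Here $\zeta_u$ is the jet of the revealed part of $H$, the matrix $\Gamma_u\ge\Gamma_{>n}$ is the covariance of the jet of the unrevealed part, and
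\[
\varrho(\zeta,\Gamma)=\int|\det\mathsf A|\,\one\{\mathsf A\text{ has index }k_N,\ \|\mathsf A\|<5J\}\,\phi_\Gamma\big((0,\mathsf A)-\zeta\big)\,\dd\mathsf A ,
\]
with $\phi_\Gamma$ the centered Gaussian density on jets. By Lemma \ref{le:fock}(a), $\varrho(\cdot,\Gamma_u/2)\le F_n:=e^{C_DN(n+1)^2}$.

Since $\varrho(\cdot,\Gamma_u)=\varrho(\cdot,\Gamma_u/2)*\phi_{\Gamma_u/2}$, we have the following form of Hamilton's estimate \cite{Ha93}:
\begin{equation}\label{eq:ham}
\|\Gamma_u^{1/2}\nabla_\zeta\log\varrho\|^2\le4\log(F_n/\varrho).
\end{equation}
Indeed, $(\Gamma_u/2)^{1/2}\nabla_\zeta\log\varrho$ is the mean of a probability measure whose density with respect to the standard Gaussian is at most $F_n/\varrho$. The squared norm of such a mean is at most twice the relative entropy.

By It\^o's formula, $\dd\varrho_u(x)=\varrho_u(x)\,V_u(x)\cdot\dd\mathsf B_u$, where $\mathsf B$ is the driving cylindrical Brownian motion and $\|V_u\|=\|\Gamma[Y_n]^{1/2}\nabla_\zeta\log\varrho\|$. For $n>n_0$ we have $V_u(x)\in\mathcal V_n(x)$. Lemma \ref{le:fock}(a) and \eqref{eq:ham} give
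\[
\|V_u(x)\|^2\le4a_n\log\frac{F_n}{\varrho_u(x)},\qquad a_{n_0}=\eta\,e^{C_D(n_0+1)^2},\qquad a_n=C_D(n+1)^3\quad(n>n_0).
\]
In particular $\varrho_uV_u$ is bounded on $[n,n+1]$, so the stochastic Fubini theorem applies. Writing $[\cdot,\cdot]$ for covariation,
\[
\dd[M^Q,M^{Q'}]_u=\int_Q\int_{Q'}\varrho_u(x)\varrho_u(x')\,V_u(x)\cdot V_u(x')\,\dd x\,\dd x'\,\dd u .
\]

3. \emph{The quadratic variation.} Stop at the first time that $M_u\le J^Ne^{-6N}$, and split $\dd[\log M]=M^{-2}\sum_{Q,Q'}\dd[M^Q,M^{Q'}]$ into two sums.

Neighboring pairs contribute at most $M^{-2}d_N\sum_Q\dd[M^Q]$. As $\E[M^Q]_\infty\le\E\Crt^\flat(Q)^2$, Lemma \ref{le:cells} shows that their total contribution has expectation at most $e^{-N}$.

For the other pairs, Lemma \ref{le:fock}(b) gives $|V_u(x)\cdot V_u(x')|\le\eps_n\|V_u(x)\|\|V_u(x')\|$, where $\eps_{n_0}=1$ and $\eps_n=C\vartheta^n$ for $n>n_0$. By the Cauchy--Schwarz and Jensen inequalities, they contribute at rate at most
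\[
\eps_n\int_B\frac{\varrho_u}{M_u}\|V_u\|^2\le4\eps_na_n\log\frac{F_n\operatorname{vol}(B)}{M_u}\le C_DN\eps_na_n(n+1)^2 .
\]
Choose $n_0$ large and then $\eta$ small, so that $C_D\sum_{n\ge n_0}\eps_na_n(n+1)^2\le\delta$.

The stopped quadratic variation of $\log M$ is then at most $\delta N+1$ w.h.p., and has expectation $O(N)$. By It\^o's formula and Doob's inequality, w.h.p.\ $|\log M_u-\log M_{n_0}|\le\delta N$ up to the stopping time. By \eqref{eq:start}, w.h.p.\ the stopping time is infinite. Let $u\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have $J>1$ by \eqref{eq:chi} and $\Sq>0$ by \eqref{eq:largeJ}. Propositions \ref{pr:ub} and \ref{pr:lb} give the first limit, and show that $\frac1N\log\Crt_N\to\max_\gamma\Sq(\gamma)$. In terms of $t=t_\gamma$,
\[
\Sq=\log J+\frac{1-J^2}{2J^2}-\frac{(t-1)^2}{4J^2}-\frac{b(t-J^2)^2}{2J^2(J^2-b)}.
\]
The derivative of this concave quadratic is $-1/J-g_b(1)>0$ at $t_1$ and $1/J-g_b(0)<0$ at $t_0$. So its maximum is attained in $(t_1,t_0)$, and it equals the right side of \eqref{eq:total}.
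\end{proof}

\section{Radius and critical value}\label{se:loc}

\begin{proof}[Proof of Theorem \ref{th:loc}]
Take $\beta=0$ and $g=g_{b_\theta}(\gamma)$. For $\alpha\in\R^2$, multiply the integrand of \eqref{eq:Z} by $\exp(\alpha_1\|x\|^2+\alpha_2\sqrt\theta X(x))$. Call the result $Z_\alpha$, and let $\psi_N(\alpha)=\frac1N\E\log Z_\alpha$, a convex function. In the notation of \eqref{eq:RS}, put
\[
m_\theta=\big(q+s,\ \theta(fw-g)\big).
\]
We claim that for $|\alpha|$ below an absolute constant, and with $C$ absolute,
\begin{equation}\label{eq:stab}
\limsup_{N\to\infty}|\nabla\psi_N(\alpha)-m_\theta|\le C|\alpha| .
\end{equation}

Since $\Var X(x)\le\|x\|^2$, the new factor multiplies the annealed bounds of Lemma \ref{le:apriori} by at most $e^{C|\alpha|(\|x\|^2+N)}$ per replica. So the moment and variance bounds of that lemma, and its part (b), remain valid after adjusting $L$ and $\ell$. Suppose for now that $\psi_N(\alpha)\ge-1$ for large $N$.

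The process $\cU$ acquires the term $\alpha_2X(x)$. With $w_{ac}=g+(p_a,x_a-x_c)$, Lemma \ref{le:cov} gives
\begin{equation}\label{eq:covX}
\frac1N\Cov\big(\cU(\xi_a),X(x_c)\big)=-f(r_{ac})\,w_{ac}+\text{a function of $\xi_a$ alone}.
\end{equation}
The last term cancels in \eqref{eq:ibp}, where the three replicas have coefficients $1,1,-2$. Equation \eqref{eq:X} also acquires the term $2\alpha_1(x_1,\omega)$. Thus \eqref{eq:P}--\eqref{eq:V} are perturbed by $O(|\alpha|)$ times polynomials in the overlaps with absolutely bounded coefficients. In \eqref{eq:P} the perturbation involves no $p$ other than $\omega$. The proof of Lemma \ref{le:contr} gives the same bounds on $m_1,m_2$, and then $d\le C\eps d+C|\alpha|$. So every limit satisfies $\|\bS-\bS^*\|_\infty\le C|\alpha|$.

Now $\partial_1\psi_N=\E\langle(x_1,x_1)\rangle$. Gaussian integration by parts and \eqref{eq:covX} give
\[
\partial_2\psi_N=\frac{\sqrt\theta}N\E\langle X(x_1)\rangle=\theta\,\E\langle f(r_{12})w_{21}-g\rangle+O(|\alpha|)+o(1).
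\]
This proves \eqref{eq:stab} under our supposition, and in particular at $\alpha=0$. As $\psi_N(0)\ge-\frac12-o(1)$ and $m_\theta$ is bounded, convexity shows that the supposition holds for all small $\alpha$.

By \eqref{eq:stab}, $\psi_N(\alpha)\le\psi_N(0)+\alpha\cdot m_\theta+C|\alpha|^2+o(1)$. Combine this with the concentration of $\log Z_\alpha$ and Chernoff's bound. For small $\delta>0$, w.h.p.\ the set of $x$ with
\begin{equation}\label{eq:bad}
\Big|\Big(\frac{\|x\|^2}N,\frac{\sqrt\theta X'(x)}N\Big)-m_\theta\Big|>\delta
\end{equation}
has $\fm_g$-mass at most $e^{-c\delta^2N}$, where $c>0$ does not depend on $\theta$. As in Proposition \ref{pr:ub}, w.h.p.\ at most $\exp N[\Sigma(\gamma,b_\theta)-c\delta^2/2]$ critical points of index $k_N$ satisfy \eqref{eq:bad}. For $\theta$ close to one, this is an exponentially small fraction of $\Crt_{N,k_N}$ by Theorem \ref{th:main}.

Finally, as $\theta\to1$ we have $w\to w_\gamma$ and
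\[
m_\theta\to(\rho_\gamma^2,\,-1-sw_\gamma)=(\rho_\gamma^2,\,u_\gamma-\rho_\gamma^2/2).
\]
By the Sudakov--Fernique and Borell--TIS inequalities, $|\sqrt\eta X''|\le C\sqrt\eta\,N$ on the ball $\|x\|^2\le2LN$ w.h.p. Taking $\delta$ small and then $\theta$ close to one, every critical point that violates \eqref{eq:bad} lies in the given window.
\end{proof}

\section{A field with three scales}\label{se:counter}

In this section $\mu=1$, but we do not normalize $D'(0)$. This does not affect \eqref{eq:hess}, \eqref{eq:Sigma} or Lemma \ref{le:det}. Let $X=X_0+X_1+X_2$ be a sum of independent fields with
\[
D_i(r)=\frac{J_i^2}{2\tau_i^2}(1-e^{-\tau_ir}),\qquad J_0=J_1=1,\quad J_2^2=J^2-2,\qquad\tau_0=1,\quad J^2\le\tau_1\le\tau_2 .
\]
Each $X_i$ has its own field $T_i$, with $T_i(x)\sim N(0,NJ_i^2)$. Write $a_i(x)=T_i(x)/N$. For $m=0,1$ define
\[
\Phi_m(a_0,\dots,a_m)=\log\sqrt{m+1}+\Psi\Big(\frac{1+\sum_{i\le m}a_i}{\sqrt{m+1}}\Big)-\frac12\sum_{i\le m}a_i^2 .
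\]
The next lemma is a first moment bound for approximate critical points. Such bounds were developed for spherical models by Huang and Sellke \cite{HS23}.

\begin{lemma}\label{le:approx}
Fix $m\in\{0,1\}$, $\tau_0,\dots,\tau_m$ and $R,\eps>0$. Let $Y=\sum_{i\le m}X_i$ and $F(x)=x+\nabla Y(x)$. There is $\delta>0$ such that w.h.p.\ every $x$ with $\|x\|\le R\sqrt N$ and $\|F(x)\|\le\delta\sqrt N$ satisfies $\Phi_m(a(x))\ge-\eps$.
\end{lemma}

\begin{proof}
By Dudley's bound and the Borell--TIS inequality, w.h.p.\ on the ball of radius $(R+1)\sqrt N$ we have, in operator norm,
\[
|a_i|\le C,\qquad\|\nabla a_i\|\le C/\sqrt N,\qquad\|\nabla^2Y\|\le C,\qquad\|\nabla^3Y\|\le C/\sqrt N .
\]
Take a union bound over a net with $e^{O(N\log N)}$ points. W.h.p.\ the GOE part of $\nabla^2Y(x)$ then has spectral measure within $o(1)$ of the semicircle law, uniformly on this ball. Consider
\[
I=\int\varphi_\delta(F(x))\prod_{i\le m}e^{Na_i(x)^2/2}\one\{|a_i(x)|\le C\}\,\dd x .
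\]
By independence $\E I=O(N)$, so $I\le e^{N\eps/4}$ w.h.p.

Let $x$ be as in the statement and $\mathsf A=\nabla F(x)$. For a small constant $h>0$,
\[
\frac1{2N}\log\det(\mathsf A^2+h^2)\le\Phi_m(a(x))+\frac12\sum_{i\le m}a_i(x)^2+\frac\eps4 .
\]
The ellipsoid $\{z:z\cdot(\mathsf A^2+h^2)z\le\delta N\}$ has volume $(2\pi e\delta)^{N/2}e^{o(N)}\det(\mathsf A^2+h^2)^{-1/2}$. For $z$ in it, Taylor's formula gives
\[
\|F(x+z)\|\le\sqrt{\delta N}\,(1+C\sqrt\delta/h^2),\qquad|a_i(x+z)-a_i(x)|\le C\sqrt\delta/h .
\]
Restricting the integral to this translated ellipsoid, we get $I\ge\exp N[-\Phi_m(a(x))-\eps/2]$ for small $\delta$. Compare the two bounds on $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counter}]
The function $\Phi_0$ is strictly concave, with maximum $\Phi_0(1)=0$. So as $\eps\downarrow0$ the compact sets $\mathcal K_\eps=\{\Phi_0\ge-\eps,\ \Phi_1\ge-\eps\}\subset\R^2$ decrease to $\{1\}\times\mathcal K$, where $\mathcal K=\{a_1:\Phi_1(1,a_1)\ge0\}$. Since $\Phi_1(1,0)=\frac12(\log2-1)<0$, we have $d:=\min\{1,\operatorname{dist}(0,\mathcal K)\}>0$.

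Take $J$ so large that \eqref{eq:largeJ} holds, $3/J\le d/2$ and $\log J\ge5$. Then fix $\eps$ so that, for all $|g|\le3/J$,
\begin{equation}\label{eq:dist}
\operatorname{dist}\big((g,g),\mathcal K_\eps\big)^2\ge(1-g)^2+d^2/8 .
\end{equation}

Apply the Kac--Rice formula with marks $\nabla X_i(x)$ and $T_i(x)$. After integration over $x$, the gradients have their unconditioned Gaussian law, with $x=-\sum_i\nabla X_i$. They are independent of the Hessian and of the $T_i$, and $\E|\det\nabla^2H|\le C_J^N$. The coordinates of $\nabla X_i$ have variance $J_i^2/(2\tau_i)\le\frac12$. Hence there is $R=R(J)$ such that w.h.p.\ every critical point satisfies
\[
\|x\|\le R\sqrt N,\qquad\|\nabla X_i(x)\|\le R\sqrt{N/\tau_i}\quad(i=1,2).
\]
Choose $\tau_1$ so large that Lemma \ref{le:approx} with $m=0$ applies to all these points. Then choose $\tau_2$ so large that it applies with $m=1$. W.h.p., every critical point now has $(a_0,a_1)\in\mathcal K_\eps$.

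Let $g=g_1(\gamma)$. Under the tilt $e^{g(T_0+T_1+T_2)}$, the pair $(a_0,a_1)$ is Gaussian with mean $(g,g)$ and covariance $I/N$. By Lemma \ref{le:det}(a) and \eqref{eq:dist}, the expected number of critical points of index $k_N$ with $(a_0,a_1)\in\mathcal K_\eps$ is at most
\[
\exp N\Big[\log J+\Psi(y_\gamma)-gt_\gamma+\frac{J^2g^2}2-\frac{(1-g)^2}2-\frac{d^2}{16}+o(1)\Big]=\exp N\Big[\Sigma(\gamma,1)-\frac{d^2}{16}+o(1)\Big].
\]
Since $b<1$, we have $\Sq(\gamma)\ge\Sigma(\gamma,1)\ge1$. Markov's inequality proves the theorem with $c=d^2/32$.
\end{proof}

\appendix
\section{Covariances}

For each $\tau$, let $X_\tau$ be stationary with covariance $\frac N2e^{-\tau\|x-x'\|^2/N}$. We define the law of $(X,T)$ by integrating the covariance of $(X_\tau-X_\tau(0),\,-2\tau X_\tau)$ against $\nu$. We set $W=(\nabla^2X-N^{-1}TI)/J$.

\begin{lemma}\label{le:cov}
Let $z=x_1-x_2$ and $r=\|z\|^2/N$, and evaluate $f,j,\kappa,j''$ at $r$. Then
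\begin{gather*}
\Cov(\nabla X(x_1),\nabla X(x_2))=fI-j\,zz^{\mathsf T}/N,\qquad\Cov(\nabla X(x_1),T(x_2))=jz,\\
\Cov(T(x_1),T(x_2))=Nj,\qquad\Cov(T(x_1),X(x_2))=-Nf+Nf(\|x_1\|^2/N).
\end{gather*}
At each point, $\nabla X$, $T$ and $W$ are independent, and $W$ is GOE. With $w_{12}=g+(p_1,z)$ and $w_{21}=g-(p_2,z)$, the covariance of $\cU$ is $NK$, where
\begin{align}
K={}&f\,(p_1,p_2)+j\,w_{12}w_{21}+K^v,\label{eq:K}\\
K^v={}&-\frac\beta J\Big[\kappa w_{21}(v_1,z)^2+2j(v_1,z)(v_1,p_2)+\kappa w_{12}(v_2,z)^2-2j(v_2,z)(v_2,p_1)\Big]\notag\\
&+\frac{\beta^2}{J^2}\Big[2j(v_1,v_2)^2-4\kappa(v_1,v_2)(v_1,z)(v_2,z)+4j''(v_1,z)^2(v_2,z)^2\Big].\label{eq:Kv}
\end{align}
\end{lemma}

\begin{proof}
Up to terms depending on only one point, the covariance of $X$ is $-ND(r)/2$. Replacing $X$ by $T$ in either argument applies $2\partial_r$. This gives the first four formulas. It also gives
\[
J\,\Cov\big(v_1\cdot W(x_1)v_1,\,X(x_2)\big)=Nj(r)(v_1,z)^2+\text{a term free of }x_2 .
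\]
Apply $p_2\cdot\nabla_{x_2}+2g\,\partial_r$ to get the mixed terms of \eqref{eq:Kv}. Apply $(v_2\cdot\nabla_{x_2})^2-2(v_2,v_2)\partial_r$ to get the last line. The statement about one point is the case $z=0$.
\end{proof}

\begin{lemma}\label{le:two}
Let $\mathsf C$ be the covariance of $(\nabla X(x_1),\nabla X(x_2))$. If $f(\ell)\le\frac12$, $r\le\ell$, $\theta\in[0,1]$ and $\eta=1-\theta$, then
\[
\det(\theta\mathsf C+\eta I)\ge\frac12\Big(\eta+\frac{\theta r}{2\ell}\Big)^N .
\]
For $\theta<1$ this is at least $\frac\eta2(r/2\ell)^{N-1}$. Moreover, for large $N$,
\begin{equation}\label{eq:int}
(2\pi)^{-N/2}\int_{\|z\|^2\le\ell N}\Big(\frac{\|z\|^2}{2\ell N}\Big)^{-(N-1)/2}\dd z\le(6\ell)^{N/2}.
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of $\mathsf C$ are $1\pm f$, each with multiplicity $N-1$, and $1\pm(f-rj)$. By convexity of $f$, we have $1-f+rj\ge1-f\ge r/(2\ell)$. Also
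\[
1+f-rj=\int\big[1+(1-2\tau r)e^{-\tau r}\big]\pi(\dd\tau)\ge1-2e^{-3/2}>\tfrac12 .
\]
This proves the determinant bound. In polar coordinates, the left side of \eqref{eq:int} is $(2e\ell)^{N/2}$ up to a polynomial factor in $N$.
\end{proof}

\end{document}
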